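\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\rmax}{\widetilde{\max}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Laplacian estimate for conical K\"ahler metrics on klt pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a projective klt pair, any two K\"ahler metrics with bounded potentials, Ricci curvature bounded below and volume form comparable to the adapted measure are uniformly equivalent. This extends the Laplacian estimate for conical K\"ahler-Einstein metrics from simple normal crossing divisors to klt singularities. The main step is a pointwise bound for the complex Hessian of harmonic functions.
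\end{abstract}
\maketitle

\section{Introduction}

Estimates for conical complex Monge-Amp\`ere equations come in two stages. The Laplacian estimate shows that the solution is uniformly equivalent to a model cone metric \cite{JMR} \cite{CGP} \cite{GP}. The $C^{2,\alpha}$-estimate starts from this equivalence: see Tian \cite{Ti} for the elliptic equation, Shen \cite{Sh} for the conical K\"ahler-Ricci flow, and \cite{Do} \cite{GS} for the linear theory. All these works need a smooth variety and a simple normal crossing divisor. On the other hand, the pairs which occur in the minimal model program and in moduli theory are only klt. Weak solutions exist on them \cite{EGZ}, but there is no model metric whose curvature could be used in the maximum principle, and the first stage has been missing. Comparisons with a model are known for special singularities, mostly Calabi-Yau cones \cite{HS} \cite{CS} \cite{dBS}. In general one knows that singular K\"ahler-Einstein metrics dominate smooth ones \cite{CC} and that they define RCD spaces \cite{Sz} \cite{GSS} \cite{FS}. These results do not say whether two such metrics on the same variety are comparable.

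In this paper we show that they are. So a klt pair carries a distinguished quasi-isometry class of K\"ahler metrics, which by \cite{GP} is the class of the cone metrics in the normal crossing case.

Let $(X,D)$ be a projective klt pair of dimension $n$, where $D$ is an effective $\mathbb Q$-divisor. We assume that the components of $D$ are $\mathbb Q$-Cartier. This is automatic if $X$ is smooth or $\mathbb Q$-factorial, or if $D=0$, and it is used only in quoting \cite{FS}. Put $X^\circ=X_{\rm reg}\setminus\mathrm{Supp}\,D$ and let $m(K_X+D)$ be Cartier. Fix an adapted measure $\mu$, that is, locally a smooth positive multiple of $|\sigma|^{2/m}$, where $\sigma$ generates $m(K_X+D)$. Consider $\omega=\theta+\ddb\varphi$, where $\theta$ is a K\"ahler form in a real ample class and $\varphi$ is bounded and $\theta$-psh. We call $\omega$ \emph{admissible} if it is a smooth K\"ahler metric on $X^\circ$ and, for some $A$,
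\begin{equation}\label{adm}
A^{-1}\mu\le\omega^n\le A\mu,\qquad \Ric(\omega)\ge-A\omega\quad\text{on }X^\circ .
\end{equation}

\begin{theorem}\label{main}
For any two admissible metrics $\omega,\omega'$ on $(X,D)$, possibly in different classes, there is a constant $C$ such that $C^{-1}\omega\le\omega'\le C\omega$ on $X^\circ$.
\end{theorem}

\begin{corollary}\label{cor}
All K\"ahler-Einstein metrics on $(X,D)$ in real ample classes, possibly twisted by smooth semipositive forms, are uniformly equivalent. Moreover, let $\omega$ be admissible, $t>0$, and $[\omega]+2\pi t\,c_1(K_X+D)$ ample. Then the implicit time step of the conical K\"ahler-Ricci flow,
\[
\omega(t)=\omega-t\big(\Ric(\omega(t))-2\pi[D]\big),
\]
is uniformly equivalent to $\omega$ and has bounded Ricci curvature on $X^\circ$.
\end{corollary}

Indeed, these metrics have bounded potentials and are smooth on $X^\circ$ by \cite{EGZ} and \cite[Appendix B]{BB}, and \eqref{adm} is read off from their equations. We do not treat the flow in continuous time, for which a lower Ricci bound is not given by the equation.

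Theorem \ref{main} follows from a linear estimate. Fix a finite cover of $X$ by small Stein open sets $U$, near whose closures $m(K_X+D)$ is trivial. Call $\omega$ \emph{$A$-regular} if it satisfies \eqref{adm}, $\omega\ge A^{-1}\omega_{FS}$, $\omega=\ddb\phi_U$ with $|\phi_U|\le A$ on each $U$, and the completion of $(X^\circ,\omega)$ is a noncollapsed $\mathrm{RCD}(-A,2n)$ space of diameter at most $A$, naturally homeomorphic to $X$.

\begin{theorem}\label{linear}
There are $r_0,C>0$, depending only on $(X,D,\mu)$, the cover and $A$, with the following property. Let $\omega$ be $A$-regular, $p\in X^\circ$, and let $u,f_1,f_2$ be smooth on $B(p,r_0)\cap X^\circ$ with
\[
\Delta u=f_1-f_2,\qquad |u|,|f_i|\le1,\qquad\Delta f_i\ge-1 .
\]
Then $|\ddb u|_\omega(p)\le C$.
\end{theorem}

On a Calabi-Yau cone, harmonic functions of subquadratic growth are pluriharmonic \cite{CH}. We turn this fact into an almost monotonicity formula. The difficulty is that the error at each scale is a priori only square summable. We improve it by applying the formula to the error itself, and by proving a quantitative form of the rigidity of cones found by Donaldson and Sun \cite{DS}. The latter replaces the \L ojasiewicz inequality of \cite{CM}, which requires a smooth cross section.

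In Section 2 we construct K\"ahler potentials close to the squared distance, prove a sharp $L^2$-estimate, and reduce Theorem \ref{main} to Theorem \ref{linear}. Section 3 contains the monotonicity formula, the rigidity estimate and the final iteration.

\section{Preliminaries}

Let $\omega$ be $A$-regular. We write $\Delta=g^{i\bar k}\partial_i\partial_{\bar k}$, $\nabla u\cdot\nabla v=\re g^{i\bar k}u_iv_{\bar k}$, $dV=(2\pi)^{-n}\omega^n$, $|E|=\int_EdV$ and $\MA(u)=(2\pi)^{-n}(\ddb u)^n$. Distances are normalized so that $\ddb|z|^2$ is the Euclidean metric, for which $|B_r|=r^{2n}$. Constants $c,C$ are uniform as in Theorem \ref{linear}. We use four groups of known facts.

(a) Volume and Laplacian comparison, the Sobolev, mean value and weak Harnack inequalities, and the interior gradient estimate for functions with bounded Laplacian hold uniformly \cite{Gi} \cite{Ji}. Also $|B(x,r)|\ge cr^{2n}$ for $r\le1$.

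(b) As the potentials are bounded, $X\setminus X^\circ$ can be cut off by functions of arbitrarily small Dirichlet energy (see \cite{Sz}). So a differential inequality $\Delta v\ge-C$ for a locally bounded $v$ extends weakly from $X^\circ$ to $X$. Together with (a), this justifies the Bochner formulas and integrations by parts below.

(c) Blow-up sequences subconverge, with convergence of volume, and the limit is a metric cone if its volume ratio is constant \cite{DG}. Bounded harmonic functions subconverge uniformly and strongly in $W^{1,2}_{loc}$, and a harmonic function on a ball of the limit is such a limit on smaller balls \cite{AH}. On a cone, harmonic functions expand in homogeneous ones. The degrees are discrete and have finite multiplicity, since the cross section is a compact RCD space \cite{Ke}.

(d) The volume form $e^{-A\phi_U}dV$ has nonnegative Ricci curvature on $X^\circ$. If $\Omega\subset U$ is Stein, removing a hypersurface gives a Stein manifold in $X^\circ$, and $L^2$ holomorphic functions extend back by normality. Thus the usual $L^2$ theorems apply on $\Omega$. In particular \cite[Ch.~VIII]{De}, if $\psi$ is psh with $\ddb\psi\ge\gamma\ge0$ and $f$ is locally Lipschitz, there is $F\in\cO(\Omega)$ with
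\begin{equation}\label{hor}
\int_\Omega|f-F|^2e^{-\psi}dV\le e^{A\,\mathrm{osc}_\Omega\phi_U}\int_\Omega|\db f|_\gamma^2e^{-\psi}dV .
\end{equation}
The same holds in $U\times\mathbb C$. Our domains will be $U$ or relatively compact sublevel sets of continuous psh functions, which are Stein.

Fix $r_0$ small, $p\in X^\circ$ and $U\supset B(p,10r_0)$. Put $q=d(p,\cdot)^2$ and $r_j=10^{-j}r_0$. \emph{At scale $j$} means that we divide $\omega$, $q$, potentials, and the functions whose Hessian is being estimated, by $r_j^2$. Then $B_r$ denotes the rescaled ball about $p$. The constant in \eqref{hor} always refers to the unscaled $\phi_U$.

For a suitable $C$, the function $r^{-2n}|B(p,r)|-Cr$ is decreasing. Let $\vartheta_j$ be its value at $r_j$ for $j\ge0$, let $\vartheta_j=\vartheta_0-1$ for $j<0$, and set
\[
\Theta_j=\tfrac13\sum_{k\in\mathbb Z}2^{-|k|}\vartheta_{j+k},\qquad \ep_j^2=\Theta_{j+1}-\Theta_j .
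\]
Then $\sum\ep_j^2\le C$, $\ep_{j\pm1}^2\le2\ep_j^2$, and $\ep_j^2\ge c2^{-j}\ge cr_j$ for $j\ge0$. We consider scales $j\ge3$ and write $\ep=\ep_j$. At scale $j$, for $r\le9$,
\begin{equation}\label{vol}
\big||B_r|-\Theta_jr^{2n}\big|+|\Delta q-n|(B_r)\le C\ep^2r^{2n-1/2}.
\end{equation}
The first bound, which holds up to $r=100$, comes from the definitions. For the second, test the measure $\Delta q\le n+Cr_j^2$ against $(4r^2-q)_+$ and use $|\nabla q|^2=q$ and the first bound. We first replace $q$ by a smooth function; compare \cite{CJN}.

\begin{lemma}\label{lemQ}
At scale $j$ there is $Q=Q_j$ on $B_9$ with $\Delta Q=n$ such that on $B_7$ we have $|\nabla Q|\le C$, $|Q-q|\le C\ep^c$, $|\nabla Q|^2-Q\le C\ep^2$ and
\[
\int_{B_7}\Big(|Q-q|+\big||\nabla Q|^2-Q\big|+|Q_{ik}|^2+|\ddb Q-\omega|^2\Big)dV\le C\ep^2 .
\]
Moreover $Q_{j+1}-Q_j$ and its gradient are $O(\ep^2)$ on $B_{0.7}$.
\end{lemma}

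\begin{proof}
Solve $\Delta Q=n$ with $Q-q\in W_0^{1,2}(B_9)$. By \eqref{vol} and Stampacchia's estimate for measure data, $\|Q-q\|_{W^{1,1}}\le C\ep^2$. By (a), $Q$ is uniformly Lipschitz on $B_8$. Hence $|Q-q|\le C\ep^c$ on $B_7$, and $|\nabla Q|^2-Q=O(\ep^2)$ in $L^1(B_8)$. The Bochner formula gives
\[
\Delta(|\nabla Q|^2-Q)\ge|Q_{ik}|^2+|\ddb Q-\omega|^2-Cr_j^2 .
\]
The mean value inequality gives the upper bound for $|\nabla Q|^2-Q$, and the weak Harnack inequality or a cut-off with bounded Laplacian gives the Hessian bounds. Finally, $Q_{j+1}-Q_j$ is harmonic and is $O(\ep^2)$ in $L^1$.
\end{proof}

A \emph{potential of size $v$} at scale $j$ is a function $\phi\in\phi_U+\re\cO(B_3)$ such that $|\phi-Q|\le v$ on $B_3$ and
\begin{equation}\label{logpsh}
|\nabla\phi|^2\le\phi\quad\text{on }B_2 .
\end{equation}
Thus $\log\phi$ is psh. As $\rho=\phi-Q$ is harmonic, \eqref{logpsh} can always be arranged by adding $C(v+\ep^2)$ to $\phi$. If $v\le C\ep$, then $P=|\nabla\phi|^2-\phi$ satisfies, on $B_2$,
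\begin{equation}\label{P}
|\nabla\rho|\le C\ep,\qquad P=2\nabla\phi\cdot\nabla\rho-\rho+O_{L^1}(\ep^2),\qquad\|P\|_{L^2}+\|\phi_{ik}\|_{L^2}\le C\ep .
\end{equation}
The next lemma is a quantitative version of constructions in \cite{DS} \cite{LS}.

\begin{lemma}\label{lempot}
There is $\ep_*>0$ such that if $\ep_j\le\ep_*$, then at scale $j$ there is a potential of size $C\ep_j$. There is also $f\in\cO(U)$ with $\int_U|f|^2e^{-\phi_U}dV\le C$ and $|f|^2e^{-\phi_U}(p)\ge\frac12$.
\end{lemma}

\begin{proof}
Consider $\mathcal F=\phi_U-Q+\sqrt{-1}\psi$, with $\psi$ real and harmonic on $B_6$. Let $e_j$ be the infimum of $\|\db\mathcal F\|_{L^2(B_6)}$ at scale $j$. By the Bochner formula, this norm controls $\sup|\db\mathcal F|$ and $\|\nabla\db\mathcal F\|_{L^2}$ on $B_5$. Clearly $e_3\le C$ and $e_{j+1}\le C(e_j+\ep_j)$. We claim that
\begin{equation}\label{e}
e_{j+1}\le\tfrac14e_j+C\ep_j\quad\text{when $\ep_j$ is small.}
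\end{equation}
Otherwise there is a sequence with $\ep_j\to0$, $\ep_j/e_j\to0$ and $e_{j+1}>e_j/4$, converging to a cone with vertex $o$. For an almost minimizing $\mathcal F$, put $\zeta=2e_j^{-1}\mathrm{Im}\,\db\mathcal F$. This real $1$-form is coclosed and bounded in $L^\infty\cap W^{1,2}(B_5)$, and $d\zeta\to0$ in $L^2$. Changing $\psi$ adds to $\zeta$ the differential of a harmonic function.

Let $W$ be half the Riemannian gradient of $Q$, so that $\mathrm{div}\,W=2n$ and $\nabla W\to\mathrm{Id}$ in $L^2$. Identifying forms with vectors, we have
\[
d(\zeta(W))=[W,\zeta]+2\zeta+o_{L^2}(1),
\]
and the first two terms are divergence free. So $\zeta(W)$ converges to a harmonic function $g$. The function $\int_0^1(g(tx)-g(o))\,dt/t$ is harmonic, and $r\partial_r$ maps it to $g-g(o)$. Approximate it by harmonic functions and subtract their differentials from $\zeta$. Now $\zeta(W)$ tends to a constant in $L^2(B_3)$. The constant is zero, as $\int\chi(Q)\zeta(W)dV=0$ for any cut-off $\chi$. Next,
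\[
\mathrm{div}\big(\zeta(W)\zeta-\tfrac12|\zeta|^2W\big)=(1-n)|\zeta|^2+o_{L^2}(1),
\]
so $\int(Q\chi'(Q)+(n-1)\chi(Q))|\zeta|^2dV\to0$. Therefore the push-forward of $|\zeta|^2dV$ by $Q$ converges on $(0,9)$ to a multiple of $x^{n-2}dx$. Since $\zeta$ is bounded, the limit is at most $Cx^{n-1}dx$, so it vanishes. Hence $e_{j+1}/e_j\to0$, which proves \eqref{e}. Only boundedly many $\ep_j$ are not small, so $e_j\le C\ep_j$ for all $j$.

Fix a large $R$. If $\ep_j$ is small enough, this bound at a larger scale gives $\mathcal F$ on $B_R$ with $\db\mathcal F$ and $\re\mathcal F-\phi_U+q$ uniformly small. Apply \eqref{hor} on $U$, with weight $\phi_U$, to $\chi e^{\mathcal F/2}$, where $\chi$ cuts off in $B_R\setminus B_{R-1}$. We get $f\in\cO(U)$ of bounded norm with $|f|e^{-\phi_U/2}$ close to $e^{-q/2}$ in $L^2(B_7)$. In the metric $e^{-\phi_U}$ on the trivial bundle, $\Delta|f|^2=|\nabla f|^2-n|f|^2$ and $\Delta|\nabla f|^2\ge-C|\nabla f|^2$. So $|f|e^{-\phi_U/2}$ is uniformly Lipschitz, and the closeness is uniform on $B_6$.

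Thus $\phi'=\phi_U-\log|f|^2$ is close to $q$ on $B_6$. Apply \eqref{hor} on $\{\phi'<25\}\cap B_6$, with weight $\phi'$, to an almost minimizer for $e_j$. This gives a holomorphic $F$ with $\|\phi_U-Q-\re F\|_{L^2(B_4)}\le C\ep_j$, and the mean value inequality finishes the proof.
\end{proof}

We call $j$ \emph{good} if $\ep_j\le\ep_*$, and we decrease $\ep_*$ when necessary. The number of other scales is bounded. The following inequality has no loss in its constant. Its proof uses the change of weight from \cite{BC}.

\begin{lemma}\label{lemsharp}
Let $\phi$ be a potential of size $C\ep$ at a good scale. For $s\le1$, put $\hat w=s-\phi-|t|^2$ and $\hat\Omega=\{\hat w>0\}\subset B_2\times\mathbb C$, with the product metric. Let $M=2n$, and let $\Pi$ be the projection of $L^2(\hat\Omega,\hat w^{M-1})$ onto holomorphic functions. Then
\[
\cQ(f,f):=\int_{\hat\Omega}|\db f|^2\hat w^M-(M-C\ep^2)\int_{\hat\Omega}|f-\Pi f|^2\hat w^{M-1}\ge0
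\]
for every locally Lipschitz $f\in L^2(\hat w^{M-1})$.
\end{lemma}

\begin{proof}
Let $v$ be the component of $f$ orthogonal to holomorphic functions in $L^2(\hat w^M)$, and let $y=\hat w+\eta$ with $\eta>0$. Then $v/y$ is orthogonal to them for the weight $e^{-\psi}=\hat w^My$. We have $\ddb\psi\ge(M+1)\gamma$, where $\gamma=\hat\omega/y+\sqrt{-1}\partial y\wedge\db y/y^2$, and
\[
|\db(v/y)|^2_\gamma\le y^{-2}(y|\db f|^2+|v|^2).
\]
As $\phi_U$ is Lipschitz, the constant in \eqref{hor} is at most $1+C\ep^2$. So
\[
(M+1)\int|v|^2\hat w^M/y\le(1+C\ep^2)\int\big(|\db f|^2+|v|^2/y\big)\hat w^M .
\]
Absorb the last term and let $\eta\to0$.
\end{proof}

We also need a telescoping argument like the one in \cite{Ti} \cite{Sh}.

\begin{lemma}\label{lemtel}
If $|f|\le1$ and $\Delta f\ge-1$ on $B(p,r_0)$, then $\sum_j\inf_{a\in\mathbb R}\|f-a\|_{L^1(B_9)}\le C$, where the ball and the measure in the $j$-th term are those of scale $j$.
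\end{lemma}

\begin{proof}
Let $M_j=\sup_{B(p,100r_j)}f$. The weak Harnack inequality for $M_j-f$ bounds the $j$-th term by $C(M_j-M_{j+1}+r_j^2)$.
\end{proof}

We close the section with the reduction to the linear estimate.

\begin{lemma}\label{lemred}
Theorem \ref{linear} implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
Write the two metrics as $\theta_i+\ddb\varphi_i$, $i=0,1$, and their volume forms as $e^{A\varphi_i-\psi_i}\mu$. For large $A$ the form $\Ric(\mu)+A\theta_i$ is K\"ahler, where $\Ric(\mu)$ denotes the smooth part, and by \eqref{adm} the function $\psi_i$ is bounded and psh with respect to it. In a rational ample class, quasi-psh functions are decreasing limits of smooth ones \cite{CGZ}. Using nearby rational classes, we find uniformly bounded smooth $\psi_{i,k}\to\psi_i$ a.e.\ such that $\Ric(\mu)+A\theta_i+\ddb\psi_{i,k}$ is K\"ahler.

Interpolate linearly to get $\theta_t$ and $\psi_{t,k}$, and solve
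\[
\omega_t^n=(\theta_t+\ddb\varphi_{t,k})^n=e^{A\varphi_{t,k}-\psi_{t,k}}\mu .
\]
The solutions are smooth on $X^\circ$ and uniformly bounded \cite{EGZ}. They are uniformly Lipschitz in $t$, since $(1-C\eta)\varphi_{t,k}-C'\eta$ is a subsolution at $t\pm\eta$. They satisfy $\Ric(\omega_t)=-A\omega_t+\alpha_t+2\pi[D]$ with $\alpha_t$ a smooth K\"ahler form. By \cite[Lemma 3.1]{FS}, which extends \cite{GSS} to pairs, the completion of such a metric is a noncollapsed RCD space with the corresponding Ricci bound, homeomorphic to $X$. The diameters are uniformly bounded by \cite{GPSS}, as the volume forms are uniformly comparable to $\mu$.

By (a), holomorphic functions are locally Lipschitz, so $e=\mathrm{tr}_{\omega_t}\omega_{FS}$ is bounded. The Chern-Lu inequality $\Delta(\log e-C\varphi_{t,k})\ge e-C'$ and (b) make this bound uniform. Hence all the $\omega_t$ are $A'$-regular, with $A'$ independent of $t$ and $k$.

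For fixed $k$, interior estimates on $X^\circ$ show that difference quotients in $t$ subconverge smoothly. Each limit $\dot\varphi$ is uniformly bounded and solves
\[
\mathrm{tr}_{\omega_t}(\theta_1-\theta_0+\ddb\dot\varphi)=A\dot\varphi+\psi_{0,k}-\psi_{1,k}.
\]
Here $|\Delta\dot\varphi|\le C$ and $\Delta\psi_{i,k}\ge-C$. Theorem \ref{linear}, applied to local potentials of $\dot\omega_t$, gives $|\dot\omega_t|_{\omega_t}\le C$. So $e^{-C}\omega_0\le\omega_1\le e^C\omega_0$, uniformly in $k$. The bound for $e$ gives local Laplacian bounds on $X^\circ$, so $\varphi_{i,k}$ subconverges locally uniformly there. The limit is $\varphi_i$ by uniqueness of bounded solutions, and the inequality passes to the limit.
\end{proof}

\section{Proof of main theorem \ref{main}}

It remains to prove Theorem \ref{linear}. Choose potentials $\phi_j$ of size $v_j\le C\ep_j$ at the good scales. For a real harmonic function $h$ on $B_3$, define at scale $j$
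\[
N_j(h)^2=\inf_F\int_{B_2}(h-\re F)^2(1-\phi_j)_+^M\,dV ,
\]
where $F$ is holomorphic on $\{\phi_j<1\}\cap B_2$. At the other scales, let $N_j(h)$ be the distance from $h$ to $\re\cO(B_1)$ in $L^2(B_1)$. In all cases $N_{j+1}\le CN_j$.

\begin{lemma}\label{lemmono}
If $j$ and $j+1$ are good, then $N_{j+1}(h)\le(1+C\kappa_j)N_j(h)$, where $\kappa_j=v_j+v_{j+1}+\ep_j^2$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_j$ and $w=(s-\phi)_+$ for $\frac1{100}\le s\le1$. Let $I(s)=\inf_F\int(h-\re F)^2w^M$. The infimum is attained by some $u=h-\re F$, which is orthogonal to holomorphic functions. By \eqref{logpsh},
\[
\Delta w^{M+1}\le(M+1)\big(s\partial_s-n-M\big)w^M .
\]
Multiply this by $u^2$ at levels slightly below $s$, and use $u$ as a competitor at those levels. As $I$ is nondecreasing, we get for almost every $s$
\[
sI'\ge(n+M)I+\frac2{M+1}\int|\nabla u|^2w^{M+1}.
\]
Regard $u$ as a function on $\hat\Omega$. Integration in $t$ turns $\hat w^k$ into $w^{k+1}/(k+1)$, and $\Pi u=0$. So $\mathcal I=s^{-n-M-2}I$ satisfies
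\begin{equation}\label{mono}
\mathcal I'\ge\cQ(u,u)-C\ep^2\mathcal I\ge-C\ep^2\mathcal I .
\end{equation}
This can be integrated, since the singular part of $\mathcal I'$ is nonnegative. Finally, $|\phi_{j+1}-\phi_j|\le C\kappa_j$ on $B_{0.3}$. Hence, with $s_*=\frac1{100}+C\kappa_j$,
\begin{equation}\label{step}
N_{j+1}(h)^2\le(1+C\kappa_j)\mathcal I(s_*),\qquad N_j(h)^2=\mathcal I(1).\qedhere
\end{equation}
\end{proof}

We need potentials with $\sum v_j\le C$. For the moment we keep those of Lemma \ref{lempot}, and we study
\[
a_j=N_j(\phi_j-Q_j)\le C\ep_j .
\]

\begin{lemma}\label{lema}
If $j$ and $j+1$ are good, then $c\,a_{j+1}^3/\ep_j^2\le a_j-a_{j+1}+C\ep_j^2$.
\end{lemma}

\begin{proof}
Take $h=\rho=\phi-Q$ in the previous proof. Put $\hat\phi=\phi+|t|^2$ and $g=\phi-n|t|^2$. Then $g$ is harmonic and $\langle\db g,\db\hat\phi\rangle=g+P$. We first show that
\begin{equation}\label{Qg}
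\cQ(g,g)\le C\ep^2 .
\end{equation}
Integration by parts shows that $\Pi(g+P)=0$, so $\|\Pi g\|\le C\ep$. It also gives
\[
\cQ(g,g)=M\int gP\hat w^{M-1}+O(\ep^2),\qquad M\int(g+P)\rho\,\hat w^{M-1}=\int\nabla\phi\cdot\nabla\rho\,\hat w^M .
\]
Insert \eqref{P} in the first formula and use the second. After integration in $t$, what remains up to $O(\ep^2)$ has the form $\int\chi(\phi)\nabla\phi\cdot\nabla\rho$, where $\chi$ vanishes on $[s,\infty)$. This is zero because $\rho$ is harmonic, and \eqref{Qg} follows.

Now let $f=g-2\rho$. Then $\cQ(f,f)\le C\ep^2$, and \eqref{P} gives $\nabla f\cdot\nabla\hat\phi-f=\rho+O_{L^1}(\ep^2)$. As $M=2n$, the mean value inequality on balls of radius $cw$ gives $|u|w^M\le C\sqrt I$. Integrating by parts,
\[
\re\cQ(u,f)=\int u\rho\,w^M+O(\ep^2\sqrt I)=I+O(\ep^2\sqrt I).
\]
The Cauchy-Schwarz inequality for $\cQ$ then yields $\cQ(u,u)\ge cI^2/\ep^2-C\ep^2I$. By \eqref{mono}, $b=\mathcal I(s_*)^{1/2}\le C\ep$ satisfies $b+cb^3/\ep^2\le a_j+C\ep^2$. On the other hand, $\phi_{j+1}-Q_{j+1}$ differs from $\rho$ by an element of $\re\cO$ and $O(\ep^2)$. So $a_{j+1}\le b+C\ep^2$ by \eqref{step}.
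\end{proof}

To sum the $a_j$, we must show that $\Theta_j$ cannot drift very slowly. The next lemma is a local analytic version of the volume comparison of \cite{Fu} \cite{Li}. We prove it with the envelopes of \cite{RW} and the method of \cite{BL}.

\begin{lemma}\label{lemcap}
Given $C_0$, there is $a>0$ with the following property. Let $\phi$ be a potential of size $C\ep$ at a good scale, and let $\Omega=\{\phi<1\}\cap B_2$. Let $G$ be continuous and psh on $B_2$, with $\fm=\int\MA(G)\in[C_0^{-1},C_0]$ and $|G-\log\phi|\le C_0$ on $\{a\le\phi\le1\}$. Suppose that, for some $T\ge1$ and $b\ge0$,
\begin{equation}\label{sub}
|F(p)|^2\le C_0e^{bT}\int_{\Omega\cap\{G\le1-T\}}|F|^2dV\qquad\text{for all }F\in\cO(\Omega).
\end{equation}
Then for $2\le k\le\ep^{-c}$, with $C$ depending also on $C_0$,
\[
n(\Theta_j/\fm)^{1/n}\le b+Ck/T+\eta,\qquad\eta=Ck^C(\ep+e^{-k/C}).
\]
\end{lemma}

\begin{proof}
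For $0\le x\le\frac14$, let $\phi^x$ be the largest psh function on $\Omega$ below $\min(\phi,xG+C_1)$, where $C_1=1+C_0+|\log a|$. We construct a competitor. Take the psh function equal to $\phi$ where $\phi\ge\frac12$ and to $\frac12(1+\log2\phi)$ elsewhere. Form its maximum with $xG-C_0$ on $\{\phi>a\}$. If $a$ is small, this maximum extends by $xG-C_0$ to $\Omega$. Hence $\phi^x$ is bounded and equals $\phi$ near $\partial\Omega$, so $\MA(\phi^x)$ has total mass $|\Omega|$. An envelope has Monge-Amp\`ere mass only on the contact set \cite{BT}, so $\MA(\phi^x)\le1_{\{\phi^x=\phi\}}dV+x^n\MA(G)$. Therefore
\begin{equation}\label{hs}
|\{\phi^x<\phi\}|\le\fm x^n .
\end{equation}

Let $\psi_t$ be the regularized supremum of $\phi^x+tx$ over rational $x\in[0,\frac14]$. Let $\tau$ be the supremum of those $x$ for which $\phi^x=\phi$ at a given point. Then $\psi_0=\phi$, $\psi_t\ge\phi+t\tau$ for $t\ge0$, and $\psi_T\le C$ on $\{G\le1-T\}$. Put
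\[
Z(t)=\inf\Big\{\int_\Omega|F|^2e^{-k\psi_t}dV':F\in\cO(\Omega),\ F(p)=1\Big\},
\]
where $dV'=(1+O(\ep^2))dV$ is a multiple of the volume form in (d). The weight is jointly psh when $t$ is regarded as the real part of a complex variable. So $-\log Z$, the logarithm of the Bergman kernel, is convex in $t$ by Berndtsson's theorem \cite{Be}; see \cite{GZ} for Stein manifolds. Let $F_0$ be the minimizer at $t=0$. Using \eqref{sub},
\begin{equation}\label{slope}
\frac k{Z(0)}\int\tau|F_0|^2e^{-k\phi}dV'\le\frac{\log Z(0)-\log Z(T)}T\le b+\frac{Ck}T .
\end{equation}

Let $d\nu$ be the probability measure proportional to $e^{-k\phi}dV'$. We claim that $|F(p)-\int Fd\nu|\le\eta\|F\|_{L^2(\nu)}$ for holomorphic $F$. As $k|\phi-q|\le C$, we may replace the weight by $\chi(q)e^{-kq}$, where $\chi$ cuts off in $[\frac14,\frac12]$. Since $F$ is harmonic, $H(s)=\int(F-F(p))(s-q)_+dV$ satisfies
\[
sH'-(n+1)H=\int(F-F(p))(s-q)_+\,d(\Delta q-n).
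\]
By \eqref{vol} and (a), $|H(s)|\le C\ep^2\sup_{q\le s}|\nabla F|\le C\ep^2k^Ce^{ks/2}\|F\|_{L^2(\nu)}$. Integrating against $(\chi e^{-ks})''ds$ proves the claim.

The claim says that the reproducing kernel at $p$ is within $\eta$ of $1$ in $L^2(\nu)$. We may assume that $\eta$ is small. So the left side of \eqref{slope} is $k\int\tau\,d\nu$, up to an error of the same form as $\eta$. By \eqref{hs} and \eqref{vol}, the set $\{\tau<x\}$ has volume at most that of the ball $\{q<(\fm/\Theta_j)^{1/n}x\}$ plus $C\ep^2$, for $x\le c$. Among sets of given volume, balls maximize the integral of $e^{-kq}$. Up to the same errors, we thus have
\[
k\int\tau\,d\nu\ge(\Theta_j/\fm)^{1/n}k\int q\,d\nu=n(\Theta_j/\fm)^{1/n}.\qedhere
\]
\end{proof}

Here is the rigidity estimate. It is the only place in the linear theory where the comparison of $\omega^n$ with $\mu$ is essential.

\begin{proposition}\label{rigid}
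Consider a sequence, indexed by $\nu$, of $A$-regular metrics, base points, and integers $j\ge0$ and $L\to\infty$, such that
\begin{equation}\label{window}
\Theta_{j+L}-\Theta_{j-L}\le L^{-11/10}.
\end{equation}
If $\Theta_j\to\Theta_\infty$, then $|\Theta_j-\Theta_\infty|\le L^{-9/10}$ for infinitely many $\nu$.
\end{proposition}

\begin{proof}
Limits and the phrase ``for large $\nu$'' refer to a fixed nonprincipal ultrafilter. Constants may depend on the sequence. Put $\delta=L^{-19/20}$. It suffices to prove that $\Theta_j-\Theta_\infty=O(\delta)$.

By \eqref{window}, $\sum_{|k|<L}\ep_{j+k}\to0$. Write $dV=e^\Phi|\sigma|^{2/m}$. By \eqref{adm}, Lemma \ref{lemtel} applies to a multiple of $-\Phi$. By averaging, we may move $j$ by at most $L/2$, pass to scale $j$, and multiply $\sigma$ by a constant, so that
\begin{equation}\label{choice}
\ep_{j+k}\le(1+|k|)/L\quad(|k|<L/2),\qquad|\Phi|\le C,\qquad\|\Phi\|_{L^1(B_9)}\le C/L .
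\end{equation}
The spaces converge to a cone $Y$ with vertex $o$. Potentials from larger scales converge to $q$ on balls of radii tending to infinity. Let $\phi=\phi_j$, and let $V=g^{i\bar k}\phi_{\bar k}\partial_i$.

\emph{Step 1: the limit ring.} Let $\cO_Y$ be the algebra of locally uniform limits on $Y$ of holomorphic functions. It is a closed space of harmonic functions. It is preserved by $r\partial_r$: differentiate along the gradient of a potential on a large ball, and correct by \eqref{P} and \eqref{hor}. Summing the exponential series, we see that it is preserved by dilations. So it contains the homogeneous components of its elements. Let $\cR_d$ be its part of degree $d$, and $\cR=\bigoplus\cR_d$. This ring has three properties.

First, its elements of positive degree have no common zero $x\ne o$. To see this, apply Lemma \ref{lempot} at points converging to $x$. By the pigeonhole principle, we can use a good scale of relative radius $r$ which is as small as we like and stays away from zero. Multiply the function in that lemma by the exponential which changes $\phi_U$ to a potential close to $q$. In the limit we get $f\in\cO_Y$ with $|f|^2\le Ce^{q/r^2}$ and $|f(x)|^2\ge\frac12e^{q(x)/r^2}$, where $C$ is independent of $r$. Thus $f(x)\neq f(o)$.

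Second, $\cR$ is finitely generated. Choose homogeneous $g=(g_1,\dots,g_l)$ vanishing simultaneously only at $o$. If $f\in\cR$ is homogeneous of large degree, then $\int|f|^2|g|^{-2n-4}e^{-q}<\infty$. Apply Skoda's division theorem \cite[Ch.~VIII, \S9]{De} to approximations of $f$ and $g$, with a constant $\eta>0$ as an extra generator. It gives $f=\sum h_ig_i+\eta h_0$ with
\[
\int|h|^2(|g|^2+\eta^2)^{-n-1}e^{-q}\le C\int|f|^2(|g|^2+\eta^2)^{-n-2}e^{-q}
\]
on large sublevel sets. Let $\nu\to\infty$, exhaust $Y$, and let $\eta\to0$. Then $f\in\sum g_i\cO_Y$, and hence $f\in\sum g_i\cR$.

Third,
\begin{equation}\label{dim}
\dim\textstyle\bigoplus_{d\le k}\cR_d\le Ck^n\qquad(k\ge1).
\end{equation}
Indeed, the mean value inequality passes to the limit and gives $|f|^2e^{-kq}\le Ck^n\int|f|^2e^{-kq}$. So the same bound $Ck^n$ holds for $\sum|f_i|^2e^{-kq}$, where $f_i$ is a homogeneous orthonormal basis. Each summand has at least half of its mass in $\{q\le2n+2\}$.

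\emph{Step 2: extension across the scales.} The psh functions $\log\phi_{j+k}$ at consecutive scales differ by $O(\ep_{j+k})$ on the annulus $\frac12\le10^{k+1}\sqrt q\le2$. Take a convex piecewise linear function of $\log q$, equal to the identity near $0$, whose slope jumps by a large multiple of $\ep_{j+k}$ in the middle of this annulus. Compose its pieces with the $\log\phi_{j+k}$, and take maxima on the overlaps. Also take the maximum with $-2L$, and extend inwards by that constant. We obtain a continuous psh function $\Psi$ on $\{q<e^{2L}\}$ with
\[
|\Psi-\log q|\le o(1)(1+|\log q|)\qquad\text{for }|\log q|<2L .
\]
For $d\ge0$ and small $\eta>0$, a direct computation using \eqref{logpsh} shows that the psh weight $\psi=(d+n)\Psi+\eta\sqrt{1+\Psi^2}$ satisfies
\begin{equation}\label{weight}
\ddb\psi\ge c_\eta(1+|\log q|)^{-3}q^{-1}\omega\qquad\text{for }|\log q|\le1.6L .
\end{equation}
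Given $f\in\cR_d$ with $d>0$, cut off its approximations near $\log q=\pm T$ and apply \eqref{hor} on $\{\Psi<1.5L\}$. The right side is at most $C_\eta T^3e^{-\eta T}+o(1)$. Let $T\to\infty$ and $\eta\to0$ slowly. By the mean value inequality and the maximum principle, we get holomorphic functions $f_\nu\to f$ with
\begin{equation}\label{lift}
\sup_{q\le e^t}|f_\nu|^2\le(\log L)\,e^{dt+o(1)|t|}\qquad(|t|\le1.4L).
\end{equation}
Let $H_d$ be the span of these extensions of a basis of $\cR_d$. Let $H_0=\mathbb C$ and $H_d=0$ for $d<0$.

Say that a sequence of holomorphic functions $g$ has \emph{order $d$} if it is bounded on each fixed ball and $\sup_{q\le e^t}|g|^2\le e^{dt+o(L)}$ for $|t|\le cL$, with some $c>0$. We claim:
\begin{equation}\label{dich}
\text{if $g$ has order $d$, then $g\in H_d+O(e^{-cL})$ on $B_3$ for some $c>0$.}
\end{equation}
Subtract the projection onto $H_d$ in $L^2(B_1)$, and suppose that the remainder $g$ is not exponentially small. Let $S_k=\int|g|^2\chi(q)dV$ at scale $j+k$, where $\chi$ cuts off in $[\frac12,1]$. Put $n_k=\log_{100}(S_k/S_{k+1})\ge-C$. For every $\Lambda$,
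\begin{equation}\label{freq}
n_{k-1},n_k\le\Lambda\quad\Longrightarrow\quad n_{k+1}\le n_k+C_\Lambda\ep_{j+k}.
\end{equation}
To check this, work at scale $j+k$ with $S(s)=s^{-n}\int|g|^2\chi(\phi/s)$. Integrate by parts along $V$, and then along $\bar V$. By \eqref{P}, the first two derivatives of $S$ in $\log s$ are $s^{-n}\int\bar g\,Vg\,\chi$ and $s^{-n}\int|Vg|^2\chi$, up to $O(\ep_{j+k}S_{k-1})$. So $\log S$ is convex in $\log s$ up to $O(\ep_{j+k})$, as long as $S_{k-1}/S$ is bounded. This boundedness holds on $[10^{-2},1]$ by hypothesis, and it persists on $[10^{-4},1]$ by continuity. This proves \eqref{freq}.

Fix a large $K$. As $S_{-K}\ge e^{-o(L)}$, the mean of $n_k$ over $-cL\le k<-K$ is at most $d+o(1)$. Averaging $n_k+\eta n_{k-1}$, we find $k<-K$ with $n_k\le d+C\eta$ and $n_{k-1}\le C/\eta$. From there on, \eqref{freq} shows that $n_k$ is nonincreasing up to $o(1)$. In particular $S_K\ge e^{-o(L)}$, so the mean of $n_k$ over $K\le k\le cL$ is at least $d-o(1)$. As $K$ and $\eta$ are arbitrary, $n_k\to d$ for each fixed $k$. Thus $g/\sqrt{S_0}$ converges to a nonzero element of $\cR_d$ which is orthogonal to $\cR_d$. This contradiction proves \eqref{dich}.

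\emph{Step 3: approximate weights.} Glue the gradient fields of the $\phi_{j+k}$ by a partition of unity to a field $\tilde V$, cut off near $\log q=-L$. For $f\in H_d$ of unit norm, apply \eqref{hor} and \eqref{weight} to $\tilde Vf$ on $\{\Psi<L\}$. By \eqref{P}, \eqref{choice} and \eqref{lift}, the right side is at most
\[
C_\eta\log L\Big(L^{-2}\sum_k(1+|k|)^5e^{-\eta|k|}+e^{-\eta L/2}\Big).
\]
Letting $\eta\to0$ slowly, we get a holomorphic function of order $d$ within $O(\delta)$ of $Vf$ in $L^2$ on $\mathcal A=B_2\setminus B_{1/10}$. By \eqref{dich}, $VH_d\subset H_d+O(\delta)$ there.

The operator $V$ is symmetric on holomorphic functions for $\int f\bar g\,\chi(\phi)dV$, where $\chi(\phi)\ge0$ is supported in $\mathcal A$. Diagonalize its compression to each $H_d$, up to the degree in which $\cR$ is generated. We obtain $z_1,\dots,z_N$ of orders $d_i>0$, whose limits generate $\cR$, and real numbers $\lambda_i\to d_i$, such that
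\begin{equation}\label{eig}
E_i:=Vz_i-\lambda_iz_i=O(\delta)\quad\text{in }W^{1,2}_{loc}(\mathcal A).
\end{equation}
The derivative bound follows from the $L^2$ bound by integration by parts, because $\db E_i=O(|\phi_{ik}|)$.

For a set $I$ of $n$ indices, let $J_I=(\bigwedge_{i\in I}dz_i)^{\otimes m}/\sigma$. As $\Phi$ is bounded, the gradient estimate shows that $J_I$ is holomorphic of order $m(\sum_Id_i-n)$. Choose monomials $z^\beta$ whose limits form a basis of $\cR$ in that degree. By \eqref{dich}, applied to them and to $J_I$,
\begin{equation}\label{jac}
J_I=\sum_\beta c_{I\beta}z^\beta+O(e^{-cL})\quad\text{on }B_3,
\end{equation}
with bounded coefficients. The divergence of $V$ with respect to $|\sigma|^{2/m}$ is $n-V\Phi$, so
\[
VJ_I=m\Big(\sum_I\lambda_i-n+V\Phi\Big)J_I+O\Big(\sum|\nabla E_i|\Big).
\]
Pair this with the $z^\beta$. After an integration by parts, the term containing $V\Phi$ is $O(1/L)$ by \eqref{choice}. The Gram matrix of the $z^\beta$ is uniformly invertible. We conclude that $\beta\cdot\lambda=m(\sum_I\lambda_i-n)+O(\delta)$ whenever $\lim c_{I\beta}\ne0$.

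For $\xi\in\mathbb R^N$, let $b(\xi)$ be the maximum of $n$ and the numbers $\sum_I\xi_i-\beta\cdot\xi/m$ for which $\lim c_{I\beta}\ne0$. This function does not depend on $\nu$, and we have shown that
\begin{equation}\label{b}
b(\lambda)\le n+O(\delta).
\end{equation}

\emph{Step 4: an exact formula for the mass.} By \eqref{dim}, any $n+1$ of the limits of the $z_i$ satisfy a nontrivial weighted homogeneous relation. Multiply the $z_i$ by $e^{Rc_i}$, where the $c_i$ are rationally independent and $R$ is large. Then one coefficient in each of these relations dominates the others by as much as we wish.

Put $\ell_i=\xi_i^{-1}\log|z_i|^2$ and $\mathbf d=(d_i)$. For $\xi=\mathbf d$, it follows that at each point of $Y\setminus\{o\}$ at most $n$ of the $\ell_i$ lie within $10$ of $\max\ell_i$. After a further weighted dilation, $\max\ell_i>10$ outside $B_{1/2}$. For $\xi$ in a fixed small neighborhood of $\mathbf d$ and large $\nu$, the same statements hold in $B_2$ with $9$ in place of $10$, the first one wherever $\max\ell_i\ge-5$.

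Let $\rmax$ be the regularized maximum of width $1$ \cite[Ch.~I, \S5]{De}. It is smooth and convex, commutes with adding constants, and ignores arguments more than $2$ below the largest. Put
\[
G_T=\rmax(-T,\ell_1,\dots,\ell_N),\qquad T\ge0 .
\]
These functions agree outside $B_{1/2}$, so $\fm(\xi)=\int_{B_2}\MA(G_T)$ is independent of $T$. We compute it for $T=0$. The measure $\MA(G_0)$ vanishes unless $n+1$ arguments are active. So it is carried by the sets
\[
\{|\ell_i|<3\text{ for }i\in I,\ \ \ell_i<3\text{ for }i\notin I\},\qquad|I|=n .
\]
On such a set we have in fact $\ell_i<-6$ for $i\notin I$. Hence $(z_i)_{i\in I}$ maps it properly to a product of annuli, with an integer degree $e_I\ge0$ which is independent of $\xi$. The function $\rmax(0,(\ell_i)_{i\in I})$ on $(\mathbb C^*)^n$ has total mass $\prod_I\xi_i^{-1}$, supported in that product. Therefore
\[
\fm(\xi)=\sum_Ie_I\prod_{i\in I}\xi_i^{-1}.
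\]
The $e_I$ are bounded, since the $\nabla z_i$ are. So \emph{the function $\fm$ is independent of $\nu$} for large $\nu$.

\emph{Step 5: the mass and the volume ratio.} We claim that
\begin{equation}\label{mass}
\fm(\lambda)=\Theta_j+O(\delta).
\end{equation}
Take $\xi=\lambda$. Put $G'=\rmax(-10,\log\phi)$, $u=G_0-G'$ and $\alpha_t=\ddb(G'+tu)$. Then $\nabla u$ and $\alpha_t$ are uniformly bounded. Let $\chi=\chi(\phi)$ cut off in $\{\frac12\le\phi\le1\}$. We have
\[
\frac d{dt}\int\chi\,\alpha_t^n=-n\int\sqrt{-1}\,\partial\chi\wedge\db u\wedge\alpha_t^{n-1}.
\]
On the support of $\partial\chi$, the identity $\sum\lambda_iz_i\,\partial G_0/\partial z_i=1$ holds for $G_0$ as a function on $\mathbb C^N$. Together with \eqref{eig} and $V\phi=\phi+P$, this shows that $\bar Vu$ and the contraction of $\alpha_t$ with $\bar V$ are $O(|E|+|P|)$. So the same is true for the contraction of the integrand with $\bar V$. The integrand is a bounded form of top degree, and $|V|^2\ge\frac12+P$. Hence it is itself $O(|E|+|P|)$, and its integral is $O(\delta)$.

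It remains to evaluate $\int\chi\,\MA(G')$, whose density is a smooth function of $\phi$ and $|\nabla\phi|^2$. Replacing both by $q$ and using \eqref{vol}, we find that it equals $\Theta_j+O(\ep)$ times its Euclidean value, which is $1$. This proves \eqref{mass}. In particular, $\fm(\mathbf d)=\Theta_\infty$.

\emph{Step 6: conclusion.} We apply Lemma \ref{lemcap} to $G_T$ twice. For $\xi=\mathbf d$, the function $\max\ell_i-\log q$ is bounded on $Y\setminus\{o\}$. So the required comparison with $\log\phi$ holds for $\xi$ near $\mathbf d$ and for large $T$ and $\nu$.

To verify \eqref{sub}, put $y_i=e^{T\xi_i/2}z_i$. The map $y$ is proper from $\{|y|<1\}\cap B_2$ to the unit ball, and this set lies in $\Omega\cap\{G_T\le1-T\}$. If $|y(p)|\le\frac12$, the mean value inequality on analytic sets (Lelong's monotonicity formula) gives
\[
|F(p)|^2\le C\int_{|y|<1}|F|^2(\ddb|y|^2)^n\le C\sum_Ie^{T\sum_I\xi_i}\int_{|y|<1}|F|^2|J_I|^{2/m}dV .
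\]

First take $\xi=\mathbf d$ and $T=c'L$ with $c'$ small. Then $y(p)\to0$ by \eqref{lift}, and \eqref{jac} gives \eqref{sub} with $b=n$. With $k=(\log L)^2$, Lemma \ref{lemcap} yields
\[
\Theta_j\le\fm(\mathbf d)+O(\delta)=\Theta_\infty+O(\delta).
\]

Next fix $\xi$ near $\mathbf d$, and fix $T$ and $k$. For large $\nu$, the terms of \eqref{jac} with $c_{I\beta}\to0$ are negligible. So \eqref{sub} holds with $b=b(\xi)$ and a constant independent of $T$. Let $\nu$, $T$ and $k$ tend to infinity, in this order. We obtain
\[
\Theta_\infty\le(b(\xi)/n)^n\,\fm(\xi)\qquad\text{for all $\xi$ near }\mathbf d .
\]
This inequality no longer involves $\nu$, so we may put $\xi=\lambda$. By \eqref{b} and \eqref{mass}, $\Theta_\infty\le\Theta_j+O(\delta)$.
\end{proof}

\begin{lemma}\label{lemsum}
The sum of $a_j$ over the good scales is at most $C$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ consist of $0$ and all the limits $\Theta_\infty$ which occur in Proposition \ref{rigid}. This bounded set is finite. Indeed, suppose that $s_k\in\mathcal S$ converge to $s$, with $s_k\ne s$. Choose one term from a sequence defining each $s_k$, so far out that $|\Theta_j-s_k|$ and $L^{-9/10}$ are both less than $|s_k-s|/3$. The resulting sequence contradicts the proposition. By the proposition again, there is $L_0$ such that \eqref{window} with $L\ge L_0$ implies $\mathrm{dist}(\Theta_j,\mathcal S)\le L^{-9/10}$.

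Discard the boundedly many $j$ which are not good or for which $[\Theta_{j-1},\Theta_{j+1}]$ meets $\mathcal S$. For the others, $\ep_j^2\le2\,\mathrm{dist}(\Theta_j,\mathcal S)$. For dyadic $\tau\le C$, the remaining indices with $\tau\le\mathrm{dist}(\Theta_j,\mathcal S)<2\tau$ form boundedly many intervals $I$, on each of which $\sum_I\ep_j^2\le C\tau$. With $L$ a large multiple of $\tau^{-10/9}$, \eqref{window} fails at every $j\in I$. Counting disjoint windows inside $I$, we get
\[
\#I\le C(L+\tau L^{21/10})\le C\tau^{-4/3},\qquad\sum_I\ep_j\le C\tau^{-1/6}.
\]
Summing Lemma \ref{lema} and using $a_j\le C\ep_j\le C\tau^{1/2}$ gives $\sum_Ia_j^3/\ep_j^2\le C\tau^{1/2}$. By H\"older's inequality,
\[
\sum_Ia_j\le\Big(\sum_Ia_j^3/\ep_j^2\Big)^{1/3}\Big(\sum_I\ep_j\Big)^{2/3}\le C\tau^{1/18}.
\]
This is summable over dyadic $\tau$.
\end{proof}

We can now finish the proof of Theorem \ref{linear}. First we improve the potentials. Let $j$ and $j+1$ be good, and let $u_j$ be the minimizer defining $a_j$. Then $|u_j|\le Ca_j$ on $B_{1/2}$. So $Q_j+u_j$, after adding a constant, is a potential of size $C(a_j+\ep_j^2)$ at scale $j+1$. Use it as the new $\phi_{j+1}$, and redefine $N_{j+1}$ accordingly. By Lemma \ref{lemsum}, we now have $\sum v_j\le C$. At a scale which is not good, use the restriction of the preceding potential, starting from $\phi_U$. Then $|\phi_j|\le C$ on $B_3$ at every scale, and Lemma \ref{lemmono} gives
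\begin{equation}\label{final}
N_{j+1}\le(1+\kappa_j')N_j,\qquad\sum_j\kappa_j'\le C .
\end{equation}

Let $u$ be as in Theorem \ref{linear}. By Lemma \ref{lemtel}, there are bounded constants $c_j$ such that the numbers $\sigma_j=\|\Delta u-nc_j\|_{L^1(B_9)}$ have bounded sum. Note that $|c_j-c_{j+1}|\le C(\sigma_j+\sigma_{j+1})$. Let $h_j$ be the harmonic replacement of $u-c_j\phi_U$ on $B_9$ at scale $j$, so that
\[
\|u-c_j\phi_U-h_j\|_{L^1(B_9)}\le C\sigma_j .
\]
The function $h_{j+1}-h_j-(c_j-c_{j+1})(\phi_U-\phi_j)$ is harmonic on $B_{0.9}$, with $L^1$ norm at most $C(\sigma_j+\sigma_{j+1})$. Since $\phi_U-\phi_j\in\re\cO$, \eqref{final} yields
\[
N_{j+1}(h_{j+1})\le(1+\kappa_j')N_j(h_j)+C(\sigma_j+\sigma_{j+1}).
\]
As $N_3(h_3)\le C$, it follows that $N_j(h_j)\le C$ for all $j$. Thus, at every scale, $u$ is within distance $C$ of a pluriharmonic function in $L^1(B_{1/2})$.

Finally, $p$ is a smooth point, so the rescaled balls converge smoothly to a Euclidean ball in rescaled holomorphic coordinates. Test against $\partial_i\partial_{\bar k}$ of a fixed bump function and let $j\to\infty$. This gives $|\ddb u|_\omega(p)\le C$, which proves Theorem \ref{linear}. By Lemma \ref{lemred}, Theorem \ref{main} follows.

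\begin{thebibliography}{99}
\bibitem{AH} L. Ambrosio, S. Honda, Local spectral convergence in $\mathrm{RCD}^*(K,N)$ spaces, Nonlinear Anal. 177 (2018).
\bibitem{BT} E. Bedford, B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).
\bibitem{BB} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019).
\bibitem{Be} B. Berndtsson, Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains, Ann. Inst. Fourier 56 (2006).
\bibitem{BC} B. Berndtsson, P. Charpentier, A Sobolev mapping property of the Bergman kernel, Math. Z. 235 (2000).
\bibitem{BL} B. Berndtsson, L. Lempert, A proof of the Ohsawa-Takegoshi theorem with sharp estimates, J. Math. Soc. Japan 68 (2016).
\bibitem{CGP} F. Campana, H. Guenancia, M. P\u aun, Metrics with cone singularities along normal crossing divisors and holomorphic tensor fields, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
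\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).
\bibitem{CC} Y. Chen, S.-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o, V. Tosatti, On K\"ahler-Einstein currents, preprint, 2025.
\bibitem{CS} S.-K. Chiu, G. Sz\'ekelyhidi, Higher regularity for singular K\"ahler metrics, Duke Math. J. 172 (2023).
\bibitem{CM} T. Colding, W. Minicozzi, On uniqueness of tangent cones for Einstein manifolds, Invent. Math. 196 (2014).
\bibitem{CGZ} D. Coman, V. Guedj, A. Zeriahi, Extension of plurisubharmonic functions with growth control, J. Reine Angew. Math. 676 (2013).
\bibitem{CH} R. Conlon, H.-J. Hein, Asymptotically conical Calabi-Yau manifolds, I, Duke Math. J. 162 (2013).
\bibitem{dBS} M. de Borbon, C. Spotti, Calabi-Yau metrics with conical singularities along line arrangements, J. Differential Geom. 123 (2023).
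\bibitem{De} J.-P. Demailly, Complex analytic and differential geometry, online book, 2012.
\bibitem{DG} G. De Philippis, N. Gigli, From volume cone to metric cone in the nonsmooth setting, Geom. Funct. Anal. 26 (2016); Non-collapsed spaces with Ricci curvature bounded from below, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{Do} S. Donaldson, K\"ahler metrics with cone singularities along a divisor, arXiv:1102.1196.
\bibitem{DS} S. Donaldson, S. Sun, Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014); II, J. Differential Geom. 107 (2017).
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, Singular K\"ahler-Einstein metrics, J. Amer. Math. Soc. 22 (2009).
\bibitem{FS} X. Fu, J. Song, Twisted K\"ahler-Einstein metrics and orbifold fundamental groups for log canonical pair, arXiv:2612.04996.
\bibitem{Fu} K. Fujita, Optimal bounds for the volumes of K\"ahler-Einstein Fano manifolds, Amer. J. Math. 140 (2018).
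\bibitem{Gi} N. Gigli, On the differential structure of metric measure spaces and applications, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{GZ} Q. Guan, X. Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications, Ann. of Math. 181 (2015).
\bibitem{GP} H. Guenancia, M. P\u aun, Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors, J. Differential Geom. 103 (2016).
\bibitem{GPSS} B. Guo, D. H. Phong, J. Song, J. Sturm, Sobolev inequalities on K\"ahler spaces, arXiv:2311.00221.
\bibitem{GS} B. Guo, J. Song, Schauder estimates for equations with cone metrics, II, arXiv:1809.03116.
\bibitem{GSS} B. Guo, J. Song, J. Sturm, Ricci entropy, RCD structures and K\"ahler spaces, arXiv:2609.28986.
\bibitem{HS} H.-J. Hein, S. Sun, Calabi-Yau manifolds with isolated conical singularities, Publ. Math. IH\'ES 126 (2017).
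\bibitem{JMR} T. Jeffres, R. Mazzeo, Y. Rubinstein, K\"ahler-Einstein metrics with edge singularities, Ann. of Math. 183 (2016).
\bibitem{Ji} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited, J. Funct. Anal. 266 (2014).
\bibitem{Ke} C. Ketterer, Cones over metric measure spaces and the maximal diameter theorem, J. Math. Pures Appl. 103 (2015).
\bibitem{LS} G. Liu, G. Sz\'ekelyhidi, Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below, Geom. Funct. Anal. 32 (2022).
\bibitem{Li} Y. Liu, The volume of singular K\"ahler-Einstein Fano varieties, Compos. Math. 154 (2018).
\bibitem{RW} J. Ross, D. Witt Nystr\"om, Analytic test configurations and geodesic rays, J. Symplectic Geom. 12 (2014).
\bibitem{Sh} L. Shen, $C^{2,\alpha}$-estimate for conical K\"ahler-Ricci flow, arXiv:1412.2420.
\bibitem{Sz} G. Sz\'ekelyhidi, Singular K\"ahler-Einstein metrics and RCD spaces, arXiv:2408.10747.
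\bibitem{Ti} G. Tian, A third derivative estimate for Monge-Amp\`ere equations with conic singularities, Chinese Ann. Math. Ser. B 38 (2017).
\end{thebibliography}
\end{document}
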